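# An integral Lefschetz theorem for Chow groups of low-degree complete intersections, and Karpenko's stabilization conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^N$ be a smooth complete intersection of $r$ hypersurfaces of degree at most $d$, over a field of characteristic $0$ or greater than $d$. We prove that $\mathrm{CH}^p(X)=\mathbb Z$ if $N\ge r\,d^{4p+16}$. For quadrics this proves Karpenko's stabilization conjecture in characteristic different from $2$. We also show that the unramified cohomology of $X$ is trivial in degrees up to about $\log_d(N/r)$. The proof combines chains of two lines with a cohomological form of the Tsen–Lang theorem that holds over arbitrary base fields.

## 1. Introduction

### Previous results

Hartshorne [Ha] asked whether Chow groups satisfy a weak Lefschetz theorem. For a smooth complete intersection $X$ of large dimension, this predicts that $\mathrm{CH}^p(X)$ is generated by $h^p$, where $h$ is the hyperplane class.

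Paranjape [Pa] proved this with rational coefficients when the dimension is large compared with $p$ and the degrees. Esnault, Levine and Viehweg [ELV] gave effective bounds, again rationally. Integrally, the case $p=1$ is classical, and the case $p=2$ over $\mathbb C$ follows for Fano complete intersections from Bloch–Srinivas [BS].

Over a general field the integral problem is hard even for quadrics. Karpenko's *stabilization conjecture* [K1] says that, for every $p$, the group $\mathrm{CH}^p$ of a smooth quadric of sufficiently large dimension is torsion-free. Karpenko proved it for $p=2,3,4$, in dimensions greater than $6$, $10$, $22$ respectively (see [K2] and [SS, §8]). Hu, Laghribi and Sun [HLS] treated $p\le 3$ in characteristic $2$. Sechin and Semenov [SS] obtained results in higher codimension for special forms, such as forms in high powers of the fundamental ideal. To my knowledge the conjecture was open for every $p\ge5$.

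Unramified cohomology was likewise understood only in low degrees: up to degree $4$ for quadrics [KRS], and up to degree $3$ for Fano hypersurfaces over special fields [CT].

### New results

Fix $d\ge2$ and a field $K$ of characteristic $0$ or greater than $d$. Let $X\subset\mathbb P^N_K$ be a smooth complete intersection of $r$ hypersurfaces of degree at most $d$. We write $H^{a,w}$ for motivic cohomology.

**Theorem A.** *If $N\ge r\,d^{4p+16}$, then the restriction $H^{a,w}(\mathbb P^N,\mathbb Z)\to H^{a,w}(X,\mathbb Z)$ is bijective for all $a$ and all $w\le p$. In particular $\mathrm{CH}^p(X)=\mathbb Z\cdot h^p$.*

**Theorem B.** *Karpenko's stabilization conjecture holds in characteristic $\ne2$. More precisely, if $X$ is the quadric of a nondegenerate form of dimension greater than $2^{2p+14}$, then the conclusion of Theorem A holds.*

**Theorem C.**

1. *If $N\ge r\,d^{i+16}$, then $H^i(K,\mu_\ell^{\otimes j})\to H^i_{\rm nr}(X,\mu_\ell^{\otimes j})$ is bijective for every prime $\ell\neq\operatorname{char}K$ and every $j$.*
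2. *Under the hypothesis of Theorem A or B, the map $H^i(K,\mu_k^{\otimes(i-1)})\to H^i_{\rm nr}(X,\mu_k^{\otimes(i-1)})$ is bijective for $1\le i\le p+1$ and every $k$ invertible in $K$.*

Theorems A and C are new already over $\mathbb C$. For $d=2$, the exponent in C(1) is optimal up to the constant $16$, because an anisotropic Pfister quadric in $\mathbb P^{2^i-1}$ kills a nonzero class of degree $i$. I do not claim that the bounds for Chow groups are optimal. The method says nothing about hypersurfaces of large degree.

### Method

The starting point is the key idea of Pan's paper on $2$-cycles [Pan], which builds on work of de Jong and Starr. The chains of two lines joining two points of a hypersurface form a complete intersection of type $(1,1,2,2,\dots,d-1,d-1,d)$. Over the function field of a surface, the Tsen–Lang theorem provides such a chain, and Pan moves the surface along it.

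For cycles of small *codimension* the relevant fields have large transcendence degree, so Tsen–Lang gives no chain. Our substitute is Theorem 4.1: under the Tsen–Lang inequality $\sum d_i^m\le N$, a complete intersection over any field behaves, in cohomological degrees up to $m-11$, as if it had a point.

The proof of Theorem 4.1 uses Voevodsky's Čech objects [V2], Quillen's power operations [Q], and Vishik's symmetric operation [Vi]. For motivic versions of Quillen's operations see also [T]. Lemma 3.3 is a variant of an argument of Sechin [Se]. The topological model is Wilson's splitting theorem [W]. The additional ingredient is Lemma 3.1, which recovers the instability lost under $\mathbb G_m$-suspension.

## 2. Cobordism and power operations

In §§2–3 and in Theorem 4.1, $\ell$ is a prime and $K$ is any field of characteristic $\ne\ell$ containing a primitive $\ell$-th root of unity.

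A *space* is a pointed motivic space, and its cohomology is reduced. A space is *finite* if it is a finite homotopy colimit of spaces $Y_+$ with $Y$ smooth. Finite spaces are compact. Stable maps between them become maps of spaces after enough $\mathbb P^1$-suspensions [V1, §5]. We use the norm residue theorem in its Beilinson–Lichtenbaum form [V2, V3]: $\mathbb Z/k(w)\simeq\tau_{\le w}R\varepsilon_*\mu_k^{\otimes w}$, where $\varepsilon$ is the change of topology from the étale site.

Put $E=\mathrm{MGL}_{(\ell)}$ and $H=H\mathbb Z/\ell$. Let $L$ be the $\ell$-local Lazard ring. An element $\lambda\in L$ of dimension $|\lambda|$ has *weight* $-|\lambda|$. Write $[k]=[k](t)$ for the $k$-series. Let $v_j$ be the coefficient of $t^{\ell^j}$ in $[\ell]$, so that $v_0=\ell$, and put $I_h=(v_0,\dots,v_{h-1})$. Choose polynomial generators $a_1,a_2,\dots$ of $L$ that include $v_1,v_2,\dots$, and put $a_0=\ell$. For a finite space $T$, put
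$$M_e(T)=\bigoplus_w E^{2w+e,w}(T).$$
This is an $L$-module graded by the weight $w$. We use the following known facts.

**(F1) The Hopkins–Morel–Hoyois theorem** [Ho, §§7–8]. We have $H\simeq\bigotimes_{i\ge0}E/a_i$, the tensor product being over $E$. The $k$-th slice of $E$ is $\Sigma^{2k,k}HL_k$, and the slice spectral sequence converges. Consequently $M_0(\operatorname{Spec}K)=L$, and $M_e(Y_+)=0$ for $e>0$ and $Y$ smooth. For finite $T$, the module $M_e(T)$ vanishes in large weights.

**(F2) Landweber–Novikov operations.** The stable operations $s_I$ raise weight by $|I|$, satisfy the Cartan formula, and have $s_\emptyset=\mathrm{id}$. The total operation $\sum b^Is_I$ multiplies the Thom class of a line bundle with Chern class $z$ by $1+\sum_{k\geq 1} b_kz^k$.

Each $I_h$ is invariant, and $v_h$ is primitive modulo $I_h$. An invariant homogeneous ideal strictly containing $I_h$ contains a power of $v_h$ [La].

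**(F3) The classifying space.** Let $\pi:\widetilde B=\mathbb A^\infty\setminus0\to B=\widetilde B/\mu_\ell$. We work in $\mathrm{SH}(B)$, the limit of the categories over the finite approximations to $B$. The ind-scheme $B$ is the $\mathbb G_m$-torsor of $\mathcal O(\ell)$ on $\mathbb P^\infty$. With $t=c_1(\mathcal O(1))$, the Gysin sequence gives
$$\operatorname{Hom}(\mathbb P^\infty_+,E)=E[[t]],\qquad \operatorname{Hom}(B_+,E)=E[[t]]/[\ell].$$
Power series are taken in the graded sense, with $t$ of weight $1$.

**(F4) Norms** [BH, §§3–5 and 16]. For a spectrum $F$ over $K$, put $\mathrm{Nm}(F)=\pi_\otimes(F_{\widetilde B})\in\mathrm{SH}(B)$. This functor is symmetric monoidal, preserves sifted colimits, and is given on smooth schemes by Weil restriction. It satisfies
$$\mathrm{Nm}(F\oplus F')=\mathrm{Nm}F\oplus\mathrm{Nm}F'\oplus\pi_\sharp F''$$
for some $F''$. For spaces $U$, the diagonal of the Weil restriction gives a natural monoidal map $\Delta:U\to\mathrm{Nm}(U)$.

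We have $\mathrm{Nm}(\mathbb P^1)=\mathrm{Th}(\bigoplus_{i=0}^{\ell-1}\mathcal O(i))$. The spectrum $\mathrm{MGL}$ is normed, and the norm of a Thom class is the Thom class of the Weil restriction.

Thus a class $x\in\mathrm{MGL}^{2w,w}(F)$ has a norm $\mathrm{Nm}(x)\in\mathrm{MGL}^{2\ell w,\ell w}(\mathrm{Nm}F)$. This operation is multiplicative. Since $\pi^*t=0$, the operation $t\cdot\mathrm{Nm}$ is additive. For a class on a space, put $P(x)=\Delta^*\mathrm{Nm}(x)$.

### The symmetric operation on $L$

Using the formal group law $+_F$, write
$$\prod_{i=1}^{\ell-1}(z+_F[i](t))=\omega+\sum_{k\ge1}\beta_kz^k.$$
Then $\omega$ is $t^{\ell-1}$ times a unit of $L[[t]]$. For $x\in M_0(T)$ of weight $w$, put
$$\mathrm{St}(x)=\omega^w\sum_I(\beta/\omega)^Is_I(x)\in M_0(T)((t)).$$
This operation is multiplicative, and additive in each weight.

Let $u$ be the Thom class of a bundle with Chern roots $z_j$. Then
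$$\mathrm{St}(u)=u\prod_j\prod_{i=1}^{\ell-1}(z_j+_F[i](t)).$$
This has no pole, and by (F4) it reduces to $P(u)$ modulo $[\ell]$. In particular, both operations acquire a factor $\omega$ under the $\mathbb P^1$-suspension $\sigma$.

Every element of the integral Lazard ring is, after suspension, the pullback of a Thom class along a map of spaces. Hence $P(\lambda)\equiv\mathrm{St}(\lambda)$ modulo $[\ell]$ after inverting $t$.

Put $\langle\ell\rangle=[\ell]/t$. Modulo $\langle\ell\rangle$ the map $P$ is a ring homomorphism, so it extends to $L\to L[[t]]/\langle\ell\rangle$. For homogeneous $\lambda$, choose a lift $\widetilde P(\lambda)\in L[[t]]$ and define
$$\Phi(\lambda)=\frac{\mathrm{St}(\lambda)-\widetilde P(\lambda)}{\langle\ell\rangle}=\sum_j\Phi_j(\lambda)t^{-j}\in L((t)).$$
For $j\ge1$, the map $\Phi_j$ is independent of the lift, is $\mathbb Z_{(\ell)}$-linear, and kills $1$. With product lifts,
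$$\Phi(\mu\lambda)=\Phi(\mu)\,\mathrm{St}(\lambda)+\widetilde P(\mu)\,\Phi(\lambda).\tag{2.1}$$

Let $h,k\ge1$. Modulo $I_h$ we have $\mathrm{St}(v_h^k)=\omega^{-k|v_h|}v_h^k$ and $\langle\ell\rangle=v_ht^{\ell^h-1}+\cdots$. Since $L/I_h$ is a domain,
$$\Phi(v_h^k)\equiv(\text{unit})\cdot v_h^{k-1}\,t^{-(\ell-1)k|v_h|-(\ell^h-1)}+\text{higher powers of }t\pmod{I_h}.\tag{2.2}$$

## 3. An instability theorem

Let $Z_1$ be the cofibre of the map $\rho:S^0\to\mathbb G_m$ given by $-1$. Put $Z_2=S^1\cup_\ell e^2$ and $Z=Z_1\wedge Z_2$. The factor $Z_1$ serves to handle real fields. For $e\ge0$, put
$$g(e)=\max\left(0,\left\lfloor\tfrac{(\ell-1)e-4}{2}\right\rfloor\right).$$

**Lemma 3.1.** *In $E$-modules over $B$, the map*
$$E\wedge Z\wedge\mathbb G_m^{\wedge e}\longrightarrow E\wedge Z\wedge\mathrm{Nm}(\mathbb G_m^{\wedge e})$$
*induced by $\Delta$ is divisible by $t^{g(e)}$.*

*Proof.* By base change we may assume that $K$ is generated by a primitive $\ell$-th root of unity over the prime field.

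Multiplication by $\rho$ is then a bijection $H^{k,w}(K)\to H^{k+1,w+1}(K)$ for $k\ge3$. Indeed, both groups vanish unless $K=\mathbb Q$, $\ell=2$ and $k\le w$. In that case they agree with the Galois cohomology of $\mathbb R$, by Tate's theorem. Thus $H^{k,*}(Z_1)=0$ for $k\ge5$. By (F1) the same holds for $E/\ell$.

Put $A=\operatorname{Hom}(Z,E\wedge Z)$. It is an iterated extension of spectra $\operatorname{Hom}(Z_1,\Sigma^{j,*}E/\ell)$ with $j\in\{0,1\}$. Hence
$$A^{k,*}(K)=0\quad\text{for }k\ge5.$$

The object $\mathrm{Nm}(S^e)\wedge\mathrm{Nm}(\mathbb G_m^{\wedge e})$ is the Thom space of a bundle of rank $e\ell$. So the map in the lemma is an element of $A^{2e\ell-e,*}(\mathrm{Nm}\,S^e)$.

Compute $\mathrm{Nm}(S^e)$ simplicially. It is the twist by $\pi$ of the simplicial set $(S^e)^{\wedge\ell}$ with its cyclic action. This action is free away from the diagonal. So the cofibre of $\Delta:S^e\to\mathrm{Nm}(S^e)$ is a finite extension of objects $\Sigma^j\widetilde B_+$ with $j\le e\ell$. Since $\widetilde B$ is contractible, the restriction
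$$A^{k,*}(\mathrm{Nm}\,S^e)\to A^{k-e,*}(B)$$
is surjective for $k\ge e\ell+4$ and injective for $k\ge e\ell+5$.

By (F3), the cokernel of $t$ in $A^{k',*}(B)$ embeds in $A^{k',*}(K)\oplus A^{k'-1,*}(K)$. This group vanishes for $k'\ge6$. Hence every element of $A^{k,*}(\mathrm{Nm}\,S^e)$ with $k\ge e\ell+6$ is divisible by $t$. Starting from $k=2e\ell-e$, we can divide $g(e)$ times. ∎

For a graded $L$-module $M$, let $M_{>i}$ be the *submodule generated by* the elements of weight greater than $i$. Put $e^+=\max(e,0)$.

**Proposition 3.2.** *Let $T=T_0\wedge Z$ with $T_0$ finite, let $M=M_e(T)$, and let $i\ge0$. Put*
$$c=(\ell-1)(i+e^+)-g(e^+)+1.$$
*Suppose that $\sum\lambda_\alpha x_\alpha\in M_{>i}$, where the $x_\alpha$ have weight $i$ and the $\lambda_\alpha\in L$ have a common dimension. Then $\sum\Phi_j(\lambda_\alpha)x_\alpha\in M_{>i}$ for all $j>c$.*

*Proof.* If $e<0$, replace $T_0$ by $S^{-e}\wedge T_0$. So we may assume $e\ge0$. Write $g=g(e)$, and note that $c\ge1$.

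Add terms with $x_\alpha$ of weight greater than $i$ to obtain a homogeneous relation $\sum\lambda_\alpha x_\alpha=0$. We write $\sum'$ for sums over the original terms. After multiplying by integers prime to $\ell$, the classes and the relation are defined in $\mathrm{MGL}$.

Put $T_1=\mathbb G_m^{\wedge e}\wedge T$. Regard $x_\alpha$ as an element of $\mathrm{MGL}^{2w_\alpha,w_\alpha}(T_1)$, so that $w_\alpha\ge i+e$. Let $w$ be the weight of the relation on $T_1$, and define
$$Q=\operatorname{fib}\Big((\lambda_\alpha):\bigoplus\Sigma^{2w_\alpha,w_\alpha}\mathrm{MGL}\to\Sigma^{2w,w}\mathrm{MGL}\Big).$$

*Step 1: a power operation for relations.* Put $p_\alpha=t\widetilde P(\lambda_\alpha)$. Consider the map
$$p=(p_\alpha):\ G=\bigoplus\Sigma^{2\ell w_\alpha,\ell w_\alpha}E[[t]]\longrightarrow G'=\Sigma^{2\ell w+2,\ell w+1}E[[t]],$$
and let $R$ be its fibre. The same matrix defines a map of $E$-modules $G_B\to G'_B$ over $B$. Its fibre $R_B$ has global sections $R/[\ell]$.

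The norms of the components of $Q$ give a map $\mathrm{Nm}(Q)\to G_B$. Its composite with $p$ is zero, because $\mathrm{Nm}$ is multiplicative and $t\cdot\mathrm{Nm}$ is additive. Fix a lift $\nu:\mathrm{Nm}(Q)\to R_B$.

For a space $U$ and a stable map $u:U\to\Sigma^{2n,n}Q$, use the Thom isomorphism to define
$$\Psi(u)=\nu\circ\mathrm{Nm}(u)\circ\Delta\in(R/[\ell])^{2\ell n,\ell n}(U).$$
This is natural for maps of spaces. Its image in $G/[\ell]$ is $(P(u_\alpha))$, where the $u_\alpha$ are the components of $u$. It satisfies $\Psi(\sigma u)=\omega\,\sigma\Psi(u)$.

For any $x:T_1\to Q$, the $E$-linear extension of $\Psi(x)$ factors through the map of Lemma 3.1 smashed with $T_0$. Hence
$$\Psi(\sigma^nx)\text{ is divisible by }t^{n(\ell-1)+g}.\tag{3.1}$$

*Step 2: a finite model.* The spectrum $\mathrm{MGL}$ is a filtered colimit of shifted Thom spaces of bundles over finite Grassmannians. By compactness, the $x_\alpha$ factor through finite stages $\Theta_\alpha$. Likewise $(\lambda_\alpha)$ restricts to a map $\bigoplus\Theta_\alpha\to\Theta'$ into a finite stage, such that the composite $T_1\to\Theta'$ is zero.

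Let $\Theta$ be the fibre of $\bigoplus\Theta_\alpha\to\Theta'$. We obtain maps $T_1\to\Theta\to Q$, whose composite $x$ has components $x_\alpha$.

For large $n$, the spectrum $\Sigma^{2n,n}\Theta$ is the suspension spectrum of a finite space $U$. Indeed, realize $\bigoplus\Theta_\alpha\to\Theta'$ by a map of spaces, take its cofibre, and use $\Sigma^{-1}\mathbb P^1=\mathbb G_m$. Enlarging $n$, we obtain a map of spaces
$$f:T'=(\mathbb P^1)^{\wedge n}\wedge T_1\to U$$
and a stable map $u:U\to\Sigma^{2n,n}Q$ with $uf=\sigma^nx$. We may also arrange that each $u_\alpha$ is the pullback of a Thom class along a map of spaces.

By (F1) and the cell structure of Grassmannians, $M_1(U)=0$, and $M^U:=M_0(U)$ is a finitely presented $L$-module.

*Step 3: the Bockstein of $\Psi(u)$.* We suppress Tate twists in this step. The spectrum $R/[\ell]$ is the fibre of
$$(p,-[\ell]):\ \operatorname{cofib}\big(([\ell],p):G\to G\oplus G'\big)\longrightarrow G'.$$
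The displayed cofibre maps to $G/[\ell]$ and to $G'/p=\Sigma R$. On $R/[\ell]$, these two maps are the projection and, up to sign, the Bockstein of $[\ell]$.

Since $M_1(U)=0$, the image of $\Psi(u)$ in the cofibre lifts to $G\oplus G'$. So there are $z_\alpha,y\in M^U[[t]]$ with the following properties:

- $\sum p_\alpha z_\alpha=[\ell]y$;
- $z_\alpha$ reduces to $P(u_\alpha)$;
- $y$ maps to the Bockstein of $\Psi(u)$, up to sign.

We may modify $(z,y)$ by elements of the form $([\ell]\varphi,p\varphi)$. Since $u_\alpha$ is pulled back from a Thom class, we can therefore take $z_\alpha=\mathrm{St}(u_\alpha)$. Thus
$$\sum p_\alpha\,\mathrm{St}(u_\alpha)=[\ell]\,y.\tag{3.2}$$

*Step 4: $f^*y$ is highly divisible.* Put
$$M'=M_0(T'),\qquad i'=i+e+n,\qquad\gamma=n(\ell-1)+g-1.$$
Then $M'$ is $M$ with weights shifted by $e+n$, and $c=(\ell-1)i'-\gamma$.

By (3.1), the image of $f^*y$ in the $G'/p$-cohomology of $T'$ equals $t^\gamma\eta$ for some $\eta$. The boundary of $\eta$ lies in $\bigoplus M_1(T')[[t]]$ and is killed by $t^\gamma$, so it is zero. Hence $\eta$ lifts to $M'[[t]]$, and
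$$f^*y\in\sum p_\alpha\varphi_\alpha+t^\gamma M'[[t]],$$
where $\varphi_\alpha\in M'[[t]]$ has weight $\ell(w_\alpha+n)-1$.

For $j<\gamma$, the coefficient of $t^j$ in $\varphi_\alpha$ has weight at least $\ell i'-\gamma=i'+c>i'$. Therefore
$$f^*y\equiv0\pmod{t^\gamma}\quad\text{in }(M'/M'_{>i'})[[t]].\tag{3.3}$$

*Step 5: computing $y$.* Work in $\overline M((t))$, where $\overline M=M^U/M^U_{>i'}$. There $\mathrm{St}(u_\alpha)=\omega^{i'}u_\alpha$ for the original terms, and $\mathrm{St}(u_\alpha)=0$ for the added terms.

Applying $\mathrm{St}$ to $\sum\lambda_\alpha u_\alpha=0$ gives $\sum'\mathrm{St}(\lambda_\alpha)u_\alpha=0$. Since $p_\alpha=t\,\mathrm{St}(\lambda_\alpha)-[\ell]\Phi(\lambda_\alpha)$, equation (3.2) becomes
$$[\ell]\Big(y+\omega^{i'}\sum{}'\,\Phi(\lambda_\alpha)u_\alpha\Big)=0.$$

The module $\overline M$ is finitely presented, so it is extended from a polynomial subring in finitely many of the $a_k$. It therefore has a finite filtration by shifts of domains $L/\mathfrak pL$, with $\mathfrak p$ a prime of that subring. In each of these domains $v_h\ne0$ for large $h$, so the series $[\ell]$ is nonzero. Hence $[\ell]$ is injective on $\overline M((t))$, and
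$$y=-\omega^{i'}\sum{}'\,\Phi(\lambda_\alpha)u_\alpha.$$
Pull back by $f$ and apply (3.3). It follows that $\sum'\Phi(\lambda_\alpha)x_\alpha$ has a pole of order at most $c$ modulo $M_{>i}$. ∎

For $c\ge0$, call a homogeneous ideal $J\subset L$ *$c$-stable* if it is invariant and $\Phi_j(J)\subset J$ for all $j>c$.

**Lemma 3.3.** *If $J$ is $c$-stable, then $L/J$ has a finite filtration whose quotients are modules $L/I_h$, generated in dimensions $\delta$ satisfying*
$$(\ell-1)\delta+\ell^h-\ell\le c.\tag{3.4}$$

*Proof.* Assume $J\ne L$. Call a homogeneous $\lambda\notin J$ *good* if $s_I(\lambda)\in J$ for $I\ne\emptyset$ and $\Phi_j(\lambda)\in J$ for $j>c$. For good $\lambda$, formula (2.1) gives
$$\Phi(\mu\lambda)\equiv\Phi(\mu)\,\omega^{-|\lambda|}\lambda\pmod{J((t))+t^{-c}L[[t]]}.\tag{3.5}$$
Hence $J+(\lambda)$ is $c$-stable. Also, $(J:\lambda)$ is invariant by the Cartan formula.

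We construct good elements $\lambda_h$ such that $I_h\lambda_h\subset J$ and (3.4) holds with $\delta=|\lambda_h|$. Start with $\lambda_0=1$. If $(J:\lambda_h)=I_h$, stop. Otherwise, by (F2), there is a least $k\ge1$ with $v_h^k\lambda_h\in J$. Put $\lambda_{h+1}=v_h^{k-1}\lambda_h$. It is nonzero and primitive modulo $J$, and $I_{h+1}\lambda_{h+1}\subset J$.

If $h=0$, then $\lambda_1$ is an integer, so it is good and satisfies (3.4).

If $h\ge1$, apply (2.2) and (3.5) to $v_h^k\lambda_h\in J$. Since $J$ is $c$-stable and $\lambda_{h+1}\notin J$, we obtain
$$(\ell-1)\,|v_h^k\lambda_h|+\ell^h-1\le c.$$
This is exactly (3.4) for $\lambda_{h+1}$. When $k\ge2$, the same formulas applied to $v_h^{k-1}\lambda_h$ show that $\Phi(\lambda_{h+1})$ has a pole of order at most $c$ modulo $J$. When $k=1$, we have $\lambda_{h+1}=\lambda_h$. In both cases $\lambda_{h+1}$ is good.

By (3.4) the construction stops. We obtain a good $\lambda$ with $(J+(\lambda))/J\cong L/I_h$, satisfying (3.4). Replace $J$ by $J+(\lambda)$ and repeat. All the elements added lie in a fixed finitely generated $\mathbb Z_{(\ell)}$-submodule of $L$, so the process ends. ∎

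**Corollary 3.4.** *Let $T$ be as in Proposition 3.2. If $\operatorname{Tor}_k^L(M_e(T),\mathbb F_\ell)$ is nonzero in a weight $w\ge0$, then $2k\le2w+e^++9$.*

*Proof.* Put $M=M_e(T)$. The quotient $M/M_{>-1}$ lies in negative weights and does not contribute. By (F1), it suffices to treat each module $M_{>i-1}/M_{>i}$ with $i\ge0$.

Well-order a set of weight-$i$ generators of this module and adjoin them one at a time. The successive quotients are cyclic modules $L/J$. Each $J$ is invariant by the Cartan formula, and $c$-stable by Proposition 3.2.

Tor commutes with filtered colimits. So, by Lemma 3.3, it suffices to treat $L/I_h$ generated in weight $i-\delta$, with (3.4). Its Tor is an exterior algebra on $h$ generators, of dimensions $\ell^j-1$ for $0\le j<h$. Thus $k\le h$, and
$$w\ \ge\ i-\delta-\frac{\ell^h-1}{\ell-1}+h\ \ge\ i-1-\frac c{\ell-1}+k.$$
Finally, $2g(e^+)\ge(\ell-1)e^+-5$, which gives $c/(\ell-1)\le i+(e^++7)/2$. ∎

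Let $E_j$ be the quotient of $E$ by all the $a_i$ other than $v_0,\dots,v_j$. Thus $E_{-1}=H$ and $E_j/v_j=E_{j-1}$. Let $\delta_j$ be the Bockstein from $E_{j-1}$-cohomology to $E_j$-cohomology. It raises the degree by $2\ell^j-1$.

**Theorem 3.5.** *Let $T=T_0\wedge Z$ with $T_0$ finite. If $0\le w\le a\le m-9$, then $\delta_m\cdots\delta_0$ vanishes on $H^{a,w}(T)$.*

*Proof.* Give $H=\bigotimes E/a_i$ its Koszul filtration $F_0\to F_1\to\cdots$. The quotient $F_k/F_{k-1}$ has one free cell for each $k$-element set of generators $a_i$. In bidegree $(a,w)$ and filtration $k$, the homology of the first differential is the weight-$w$ part of
$$\operatorname{Tor}_k^L(M_{a-2w+k}(T),\mathbb F_\ell).$$
By Corollary 3.4, this vanishes for $k>a+9$.

A class $x\in H^{a,w}(T)$ lifts to some $F_k$, by compactness. If $k>a+9$, the image of this lift in $F_k/F_{k-1}$ is a Koszul cycle, and hence a boundary. Subtracting the corresponding boundary from the lift shows that $x$ lifts to $F_{k-1}$. So $x$ lifts to $F_m$.

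Up to sign, $\delta_m\cdots\delta_0$ is the projection of $H=E_m\otimes E/v_0\otimes\dots\otimes E/v_m$ onto the top cell of the last $m+1$ factors. It therefore vanishes on $F_m$. ∎

## 4. A cohomological Tsen–Lang theorem

Let $\Gamma\subset\mathbb P^N$ be a smooth complete intersection of degrees $d_1,\dots,d_r$. Let $C$ be the cofibre of $\Gamma_+\to S^0$. The map $S^0\to C$ makes the smash powers $C^{\wedge s}$ into a direct system.

**Theorem 4.1.** *Suppose $\sum d_i^m\le N$. For every finite space $T_0$, every $a\le m-11$ and every $w$, the pro-group $\{H^{a,w}(T_0\wedge C^{\wedge s},\mathbb Z/\ell)\}_s$ is zero.*

*Proof.* *Step 1: nilpotence.* Let $I\subset L$ be the ideal of pushforwards of classes in $M_0(\Gamma_+)$.

By Poincaré duality, each element of $I$ factors through $E\wedge\Gamma_+\to E$. So it maps to zero in the homotopy of $E\wedge C$. Hence, for every $E$-module $Q$ and every space $T$, the ideal $I$ annihilates the image of $Q^{**}(T\wedge C)\to Q^{**}(T)$.

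The class of $\Gamma$ in $M_0(\mathbb P^N_+)=L[t]/(t^{N+1})$ is $\prod[d_i](t)$. The intersection pairing on this ring is perfect. Thus the coefficients of $t^0,\dots,t^N$ in $\prod[d_i](t)$ lie in $I$.

Suppose a prime ideal containing $I$ omits some $v_h$ with $h\le m$, and choose $h$ minimal. Modulo this prime, the formal group law has height $h$. So $\prod[d_i](t)$ vanishes to order exactly
$$\sum_i\ell^{\,h\cdot\operatorname{ord}_\ell(d_i)}\le\sum_id_i^m\le N,$$
a contradiction. Hence $v_0,\dots,v_m$ are nilpotent modulo $I$. They therefore act nilpotently on the pro-groups
$$\mathbf Q^{a,w}=\{Q^{a,w}(T_0\wedge Z\wedge C^{\wedge s})\}_s.$$

*Step 2: $\mathbf H^{a,w}=0$ for $a\le m-9$.* This is clear for $w<0$. For $a\le w$, motivic cohomology equals étale cohomology. The space $C$ is étale-locally connected, so the étale cohomology of $T_0\wedge Z\wedge C^{\wedge s}$ vanishes in degrees less than $s$. This settles the case $a\le w$.

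Now use induction on $a$, and assume $0\le w<a$. Put $k_{-1}=a$ and $k_j=k_{j-1}+2\ell^j-1$. We claim that $\mathbf E_j^{k,*}=0$ for $k<k_j$ and $-1\le j\le m$. For $j=-1$ this is the induction hypothesis.

Assume the claim for $j-1$. The long exact sequence for $E_j/v_j=E_{j-1}$ shows that $v_j$ is injective on $\mathbf E_j^{k,*}$ for all $k<k_j$. Multiplication by $v_j$ does not raise the degree, and it is nilpotent. So these pro-groups vanish, which proves the claim.

In particular $\mathbf E_j^{k_{j-1},*}=0$, so $\delta_j$ is injective on $\mathbf E_{j-1}^{k_{j-1},*}$. Thus $\delta_m\cdots\delta_0$ is injective on $\mathbf H^{a,w}$. It is also zero, by Theorem 3.5. Hence $\mathbf H^{a,w}=0$.

*Step 3: removing $Z$.* For any space $T$, the group $H^{a+1,w}(T\wedge Z_2)$ surjects onto $H^{a,w}(T)$. So $\{H^{a,w}(T_0\wedge Z_1\wedge C^{\wedge s})\}_s=0$ for $a\le m-10$. Next use the exact sequence
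$$H^{a-1,w-1}(T)\xrightarrow{\ \rho\ }H^{a,w}(T)\to H^{a+1,w}(T\wedge Z_1)$$
with $T=T_0\wedge C^{\wedge s}$. The theorem follows by induction on $w$. ∎

### Reformulation for cycle modules

We return to a field $K$ of characteristic $0$ or greater than $d$. From now on, all fields are finitely generated over $K$.

We use Rost's cycle modules $M$ and their cohomology groups $A^j(Y,M_i)$ [Ro]. For smooth $Y$, these are computed by the complex with terms $\bigoplus_{y\in Y^{(j)}}M_{i-j}(\kappa(y))$. They are contravariant, homotopy invariant, and have transfers.

Fix $q\ge0$. Call a pair $(M,i)$ *admissible* if one of the following holds:

- **(a)** $M$ is a cycle module of $\mathbb Z[1/d!]$-modules, and $i$ is arbitrary.
- **(b)** $M_*(F)=H^*(F,\mu_\ell^{\otimes(*+k)})$ for a prime $\ell\le d$ and an integer $k$, and $i\le q$.

Admissibility is preserved when $i$ is lowered.

For $Y$ smooth over $F$, let $\widetilde A^j(Y,M_i)$, for $j\ge-1$, be the cohomology of the cycle complex augmented by $M_i(F)$. Call $Y$ *$n$-acyclic* if $\widetilde A^j(Y_{F'},M_i)=0$ for all $j\le n$, all admissible pairs, and all extensions $F'/F$.

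**Lemma 4.2.** *Let $W\to S$ be a smooth morphism of smooth varieties whose fibres are $n$-acyclic. Then, for admissible pairs, $A^j(S,M_i)\to A^j(W,M_i)$ is bijective for $j\le n$ and injective for $j=n+1$.*

*Proof.* Filter the cone of the pullback map of cycle complexes by codimension in $S$, as in [Ro, §8]. Its $k$-th graded piece is the sum, over $s\in S^{(k)}$, of the augmented complexes of $W_s$ with coefficients $M_{i-k}$, shifted by $k$. So the cone has no cohomology in degrees at most $n$. ∎

**Corollary 4.3.** *Let $\Gamma\subset\mathbb P^N_F$ be a smooth complete intersection of degrees $d_i\le d$, with $\sum d_i^m\le N$ and $m\ge q+n+13$. Let $Y$ be smooth over $F$. If $Y_{F'}$ is $n$-acyclic whenever $\Gamma(F')\ne\emptyset$, then $Y$ is $n$-acyclic.*

*Proof.* The hypothesis is stable under field extension, so it suffices to prove the vanishing over $F$. For pairs of type (a), use transfers and a zero-cycle of degree $\prod d_i$ on $\Gamma$.

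For pairs of type (b), transfers allow us to adjoin $\mu_\ell$. The groups $A^j(-,M_i)$ are then the cohomology groups of the Bloch–Ogus sheaf $\mathcal H^i$. Let $T_0$ be the cofibre of $Y_+\to S^0$, so that $\widetilde A^j(Y,M_i)=H^{j+1}(T_0,\mathcal H^i)$.

The Beilinson–Lichtenbaum theorem gives a triangle
$$\mathbb Z/\ell(i-1)\to\mathbb Z/\ell(i)\to\mathcal H^i[-i].$$
For $j\le n+1$ we have $i+j+1\le m-11$. So Theorem 4.1 shows that the pro-group $\{H^j(T_0\wedge C^{\wedge s},\mathcal H^i)\}_s$ is zero for $j\le n+1$.

On the other hand, apply Lemma 4.2 to $Y\times\Gamma^k\to\Gamma^k$. It gives $H^j(T_0\wedge\Gamma^k_+,\mathcal H^i)=0$ for $j\le n+1$ and $k\ge1$. The space $C^{\wedge s}\wedge\Gamma_+$ is an iterated extension of nonnegative suspensions of such $\Gamma^k_+$. Hence all transition maps in our pro-group are surjective. So every term vanishes, including the term $s=0$. ∎

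## 5. Chains of two lines

A *system of type* $\mathbf d=(d_1,\dots,d_r)$ is a list $f$ of polynomials on an affine space $V$ with $\deg f_i\le d_i$. We assume $1\le d_i\le d$ and that some $d_i\ge2$. Let $F_i$ be the part of $f_i$ of degree $d_i$. Define:

- $\Sigma(f)\subset V$, the cone on which $dF_1,\dots,dF_r$ are linearly dependent;
- $b(f)=\operatorname{codim}\Sigma(f)$, the Birch rank of $f$;
- $Y(f)$, the smooth variety on which all $f_i$ vanish and the $df_i$ are linearly independent.

Let $f_{ij}(x;y)$ be the part of $f_i(x+y)$ of degree $j$ in $y$. For $x,x'\in V$, let $f^{x,x'}$ be the following system in the variable $y$:
$$f_{ij}(x;y-x)\quad(1\le j\le d_i),\qquad f_{ij}(x';y-x')\quad(1\le j<d_i).$$

When $x,x'\in Y(f)$, we have
$$\sum_{j\ge1}f_{ij}(x;y-x)=f_i(y)=\sum_{j\ge1}f_{ij}(x';y-x').\tag{5.1}$$
So the system says that $f$ vanishes on both lines $xy$ and $x'y$. Its type $\mathbf d'$ is obtained by replacing each $d_i$ with $(1,1,\dots,d_i-1,d_i-1,d_i)$. This is the affine form of Pan's space of chains. Let $r'$ be the length of $\mathbf d'$.

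**Lemma 5.1.** *The locus of $(x,x')\in V^2$ where $b(f^{x,x'})<b'$ is closed, of codimension at least $b(f)-r'-b'+2$.*

*Proof.* We may work over an algebraically closed field. The top forms of $f^{x,x'}$ are the $f_{ij}(x;y)$ and the $f_{ij}(x';y)$ in the ranges above. Let $g_1,\dots,g_{r'}$ be their gradients in $y$. Fix a nonzero vector $(c_k)$. We claim that the zero locus of $\sum c_kg_k$ has codimension at least $b(f)$ in $V^3$.

Assign to the gradient of $f_{ij}(x;y)$ the multidegree $(d_i-j,0,j-1)$ in $(x,x',y)$. This is the multidegree of its leading part. Treat $f_{ij}(x';y)$ similarly. Give $x,x',y$ positive weights that separate the distinct multidegrees occurring.

Take the component of $\sum c_kg_k$ in the largest assigned weight having a nonzero coefficient. Passing to this component cannot decrease the dimension of the zero locus. Up to exchanging $x$ and $x'$, the component is $\nabla_yF_{(j)}(x;y)$. Here $F$ is a nontrivial linear combination of those $F_i$ having one common degree $\delta$, and $F_{(j)}$ is the part of $F(x+y)$ of degree $j$ in $y$.

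The zero locus of this component is empty or a weighted cone. In the second case all its irreducible components meet the diagonal $x=x'=y$, at the origin. On the diagonal, the gradient equals $\binom{\delta-1}{j-1}dF(y)$. The binomial coefficient is nonzero by our assumption on the characteristic. So the intersection with the diagonal lies in $\Sigma(f)$, and the claim follows.

Letting $(c_k)$ vary in $\mathbb P^{r'-1}$, the locus where the $g_k$ are dependent has codimension at least $b(f)-r'+1$ in $V^3$. Its fibres over $V^2$ are the cones $\Sigma(f^{x,x'})$. Closedness follows from semicontinuity, and the bound follows by counting dimensions. ∎

Fix $n_0\ge0$ and put $m=q+n_0+13$. Let $\mathbf d^{(s)}$ be the type obtained from $\mathbf d$ by applying $\mathbf d\mapsto\mathbf d'$ exactly $s$ times. Let $r_s$ be its length, and let $\kappa_s$ be the sum of the $m$-th powers of its entries. Both numbers are nondecreasing in $s$.

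**Theorem 5.2.** *Let $-1\le n\le n_0$, and let $f$ be a system of type $\mathbf d$ over a field $F$. If*
$$b(f)>\kappa_{n+1}+(n+1)(3r_{n+1}+n_0),$$
*then $Y=Y(f)$ is $n$-acyclic.*

*Proof.* We use induction on $n$, for all types and fields at once. Put $b=b(f)$.

*Step 1: reduction to the case $Y(F)\ne\emptyset$.* A general linear subspace $\mathbb P^{b-1}\subset\mathbb P(V)$ misses $\mathbb P(\Sigma(f))$. By Bertini's theorem, it meets $\{F_1=\dots=F_r=0\}$ in a smooth complete intersection $\Gamma$. We have $\sum d_i^m=\kappa_0\le b-1$.

If $F$ is finite, such a subspace exists over every finite extension of sufficiently large degree. Transfers from two extensions of coprime degrees then let us assume that it exists over $F$. By Corollary 4.3, we may assume $\Gamma(F)\ne\emptyset$.

A point of $\Gamma$ is a smooth point of the projective closure of $Y$, at which this closure is transverse to the hyperplane at infinity. By the moving lemma for zero-cycles, $Y$ has a zero-cycle of degree $1$. Using transfers again, we may assume that $Y$ has a rational point $x_0$. This already settles the case $n=-1$.

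*Step 2: the space of chains.* Let $n\ge0$ and put $b'=b-3r_1-n_0$. Let $S\subset Y\times Y$ be the open set where $b(f^{x,x'})\ge b'$. The variety $Y\times Y$ has codimension $2r$ in $V^2$. So, by Lemma 5.1, the complement of $S$ in $Y\times Y$ has codimension at least $n+1$. Hence
$$A^j(Y\times Y,M_i)\to A^j(S,M_i)$$
is injective for $j\le n$.

Let $W\to S$ be the smooth family with fibres $Y(f^{x,x'})$. Since $b'>\kappa_{n+1}+n(3r_{n+1}+n_0)$, the induction hypothesis for the type $\mathbf d'$ shows that these fibres are $(n-1)$-acyclic. By Lemma 4.2,
$$A^j(Y\times Y,M_i)\to A^j(W,M_i)\quad\text{is injective for }j\le n.\tag{5.2}$$

*Step 3: the homotopy.* For $(x,x',y)\in W$ and $u\in\mathbb A^1$, the point $z=x+u(y-x)$ satisfies $f(z)=0$. It lies in $Y$. This is clear for $u=0$. For $u\ne0$, the identity
$$u\,df_i(z)=\sum_{j\ge1}u^j\,\nabla_yf_{ij}(x;y-x)$$
shows that the $df_i(z)$ are independent, because the gradients on the right are independent on $W$.

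By (5.1), the same argument applies with $x'$ in place of $x$. So the three maps $x,y,x':W\to Y$ are $\mathbb A^1$-homotopic. By (5.2), the two projections $Y\times Y\to Y$ induce the same map on $A^j$ for $j\le n$.

Restrict this equality to $Y\times\{x_0\}$. It shows that every class in $A^j(Y,M_i)$ is pulled back from $\operatorname{Spec}F$. The point $x_0$ also shows that pullback from $\operatorname{Spec}F$ is injective. The same argument works over every extension of $F$, so $Y$ is $n$-acyclic. ∎

## 6. Proofs of Theorems A, B and C

We may assume that $X$ is not linear. Let $f$ be its system of homogeneous equations on $V=\mathbb A^{N+1}$. Since $X$ is smooth, the cone $\Sigma(f)$ meets $\{f=0\}$ only at the origin. Hence $b(f)\ge N+1-r$. Moreover, $Y=Y(f)$ is the punctured cone over $X$.

Take $n_0=n$, so that $m=q+n+13$. By Theorem 5.2, $Y$ is $n$-acyclic provided that
$$N\ge r+\kappa_{n+1}+(n+1)(3r_{n+1}+n).\tag{6.1}$$
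We have $r_{n+1}\le r(2d-1)^{n+1}$, $\kappa_{n+1}\le r_{n+1}d^m$, and $(n+2)^2\le d^m$. So (6.1) follows from
$$N\ge2r(2d-1)^{n+1}d^{\,q+n+13}.\tag{6.2}$$

Assume (6.1). The $\mathbb G_m$-torsor $Y\to X$ has a Gysin sequence
$$A^{j-1}(Y,M_i)\to A^{j-1}(X,M_{i-1})\xrightarrow{\ h\ }A^j(X,M_i)\to A^j(Y,M_i).$$
For $j=0$ it gives $A^0(X,M_i)=M_i(K)$. For $1\le j\le n$ it shows that $h$ is bijective. When $j=1$, the first arrow vanishes because the classes in $A^0(Y,M_i)$ are constant. Thus $A^j(X,M_i)=M_{i-j}(K)\,h^j$. In other words, for all admissible pairs,
$$A^j(\mathbb P^N,M_i)\xrightarrow{\ \sim\ }A^j(X,M_i)\qquad(j\le n).\tag{6.3}$$

**Proof of Theorem A.** Take $n=q=p$. Since $2d-1\le d^2$, the hypothesis implies (6.2).

Let $w\le p$, and let $\Lambda$ be $\mathbb Z[1/d!]$ or $\mathbb Z/\ell$ for a prime $\ell\le d$. Consider the coniveau spectral sequence
$$E_2^{j,i}=H^j\big(X,\mathcal H^i(\Lambda(w))\big)\Rightarrow H^{i+j,w}(X,\Lambda),$$
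and the same spectral sequence for $\mathbb P^N$. The $E_2$-terms are the cohomology groups of the cycle modules formed by the motivic cohomology of fields. They vanish for $j>w$, because motivic cohomology vanishes in negative weights.

For $\Lambda=\mathbb Z[1/d!]$, these cycle modules are of type (a). For $\Lambda=\mathbb Z/\ell$, the sheaf $\mathcal H^i(\Lambda(w))$ is zero for $i>w$, and is of type (b) for $i\le w$. By (6.3), restriction is an isomorphism on motivic cohomology of weight $w$ with coefficients in $\Lambda$.

The integral cohomology of the cone of restriction is therefore $d!$-power torsion. It is also uniquely divisible by every prime $\ell\le d$. So it is zero. Taking $(a,w)=(2p,p)$ gives $\mathrm{CH}^p(X)=\mathbb Z\cdot h^p$. ∎

**Proof of Theorem B.** For one quadric, $\mathbf d^{(s)}$ consists of one entry $2$ and $2s$ entries $1$. So $r_s=2s+1$ and $\kappa_s=2^m+2s$. With $n=q=p$, the right side of (6.1) is
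$$2^{2p+13}+2p+3+(p+1)(7p+9)\le2^{2p+14}.$$
The proof of Theorem A now applies. ∎

**Proof of Theorem C.** For (1), take $n=0$ and $q=i$. The hypothesis implies (6.2). Apply (6.3) with $j=0$, using type (b) if $\ell\le d$ and type (a) if $\ell>d$.

For (2), the Beilinson–Lichtenbaum theorem gives an exact sequence
$$H^{i,i-1}(X,\mathbb Z/k)\to H^i_{\text{ét}}(X)\to H^i_{\rm nr}(X)\to H^{i+1,i-1}(X,\mathbb Z/k)\to H^{i+1}_{\text{ét}}(X),$$
where étale and unramified cohomology have coefficients $\mu_k^{\otimes(i-1)}$. Compare it with the same sequence for $\mathbb P^N$. The motivic terms agree by Theorem A or B. The étale terms agree by the weak Lefschetz theorem and the Hochschild–Serre spectral sequence, since $i+1<\dim X$. The five lemma and the equality $H^i_{\rm nr}(\mathbb P^N)=H^i(K)$ finish the proof. ∎
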